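\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand\norm[1]{\left\lVert#1\right\rVert}

\title{On H\"ormander's theorem for stochastic Volterra equations with fractional kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

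\begin{document}
\maketitle

\begin{abstract}
We prove a H\"ormander theorem for stochastic Volterra equations in $\R^d$ with fractional kernels and degenerate, additive or multiplicative noise. The Hurst parameter $H>0$ may be arbitrarily small. Lie brackets are replaced by derivatives of the coefficients indexed by rooted trees. Under a non-resonance condition on the kernels, the solution has a smooth density on the open set where these derivatives span $\R^d$. For every $H\in(0,1)\setminus\{\frac12\}$, this covers the strong H\"ormander condition, as well as equations whose Brownian counterpart has a singular law. We deduce a smoothing estimate for the associated Kolmogorov equation with measurable terminal data. For analytic coefficients and a common kernel with irrational $H$, we show that the solution has a density if and only if it is not confined to a hyperplane. This holds at every time for additive noise, and at all but countably many times for multiplicative noise. It is false for every rational $H$.
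\end{abstract}

\section{Introduction}\label{intro}
Let $X$ be the solution of the stochastic Volterra equation in $\R^d$
\begin{equation}\label{sve}
X_t=g(t)+\int_0^tk_\beta(t-s)\,b(s,X_s)\,\dd s+\sum_{i=1}^r\int_0^tk_\alpha(t-s)\,\sigma_i(s,X_s)\,\dd W^i_s .
\end{equation}
Here $W$ is an $r$-dimensional Brownian motion, the stochastic integrals are It\^o integrals, and
\[
k_\gamma(t)=\frac{t^{\gamma-1}}{\Gamma(\gamma)}1_{\{t>0\}},\qquad \beta>0,\qquad \alpha=H+\tfrac12,\quad H>0 .
\]
When $\sigma$ is constant, the noise is a Riemann--Liouville fractional Brownian motion with Hurst parameter $H$. Equations of this type, usually with $\alpha=\beta$ and small $H$, are the basis of rough volatility modelling \cite{ALP,GJR}.

Bondi and Flandoli \cite{BF} lift the equation with additive noise to a Markov process of curves, and solve the corresponding Kolmogorov equation for smooth terminal data; see also \cite{GP,VZ}. They then ask whether the noise has a smoothing effect, and meet an obstruction. The noise is finite dimensional, the state space is not, and the range of the covariance operator does not even contain the direction of the noise \cite[Section 5.1]{BF}. Regularization results for \eqref{sve} such as \cite{Ha} assume that $\sigma\sigma^\top$ is invertible. For $\alpha=\beta=1$, smoothing by a degenerate noise is described by H\"ormander's theorem \cite{Ho,Ma}. Our aim is to find and prove its counterpart for \eqref{sve}.

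H\"ormander's theorem has been extended to differential equations driven by fractional Brownian motion and other Gaussian rough paths \cite{BH,CF,CHLT,HP}, and to classes of delay and path-dependent equations \cite{CE,ORS}. These results are stated in terms of brackets, and their proofs rest on a Jacobian flow and on versions of Norris' lemma \cite{No}. For Volterra equations, smooth densities are known for regular kernels and nondegenerate fractional noise with $H>\frac12$ \cite{BMN}, and for scalar equations in the plane \cite{RS}. Equation \eqref{sve} has in general neither a finite dimensional flow nor a chain rule. To our knowledge, no H\"ormander theorem was available for it, except when it reduces to a differential equation.

It turns out that brackets are not the right objects. Let $E(y)$ be the smallest subspace $E\subset\R^d$ which contains $\sigma_1(T,y),\dots,\sigma_r(T,y)$ and satisfies
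\[
D^lb(T,y)(E,\dots,E)\subset E,\qquad D^l\sigma_i(T,y)(E,\dots,E)\subset E,\qquad l\ge1,\ i=1,\dots,r,
\]
where $D$ is the derivative in space. For $\alpha=\beta$, our results are the following.
\begin{enumerate}
\item If $H$ is irrational, then $X_T$ has a $C^\infty$ density on $\{y:E(y)=\R^d\}$. If $\alpha=p/q$ in lowest terms, the same is true provided that $\R^d$ is spanned by expressions containing $b$ at most $q-2$ times (Theorem \ref{main}). With $q$ in place of $q-2$ the statement is false (Example \ref{ex_res}).
\item If $H$ is irrational and the equation is autonomous with analytic Lipschitz coefficients, then the law of $X_T$ is absolutely continuous on its affine hull. Hence $X_T$ has a density if and only if its covariance matrix is invertible, just like a Gaussian vector. We prove this for all $T$ if the noise is additive, and for all but countably many $T$ otherwise (Theorem \ref{analytic}). For every rational $H$ there is a counterexample with polynomial coefficients (Example \ref{ex_rat}).
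\end{enumerate}
Thus memory can create a density where the Brownian equation has none (Example \ref{ex_gain}). On the other hand, the classical parabolic bracket condition is not sufficient (Example \ref{ex_par}). Conditions in which individual derivatives replace brackets were found by Nualart and Sanz \cite{NS} for equations driven by the Brownian sheet.

We do not estimate the Malliavin matrix. As in \cite{FP}, we bound the characteristic function of $X_T$ using only the noise in a short final window. There we expand $X_T$ in iterated integrals indexed by trees; for such expansions see \cite{BK,CHPP}. Two steps are new. First, a monodromy argument shows that every nontrivial combination of fractional tree integrals is a multilinear form of infinite rank. Second, a stopping argument over finitely many nested windows finds one in which such a form dominates all terms of higher degree, even though the past is rough. That high rank forces rapid decay of oscillatory integrals is a principle going back to Weyl and Birch \cite{Bi}; see \cite{HMP} for a related use of rank on Wiener chaos.

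Section \ref{sec_trees} introduces the tree expansions. Section \ref{sec_rank} contains the rank theorem and the oscillatory estimate. In Section \ref{sec_main} we prove the H\"ormander theorem and apply it to the Kolmogorov equation. Section \ref{sec_an} treats analytic coefficients. A regularity lemma is proved in Appendix \ref{app}.

\section{Tree expansions for the stochastic Volterra equation}\label{sec_trees}
We work on a filtered probability space $(\Omega,\cF,(\cF_t),\PP)$ satisfying the usual conditions, and fix $T>0$. We set
\[
V_0=b,\qquad V_i=\sigma_i,\qquad \dd W^0_s=\dd s,\qquad \kappa=\min\{H,\beta,\tfrac12\}.
\]
The norm of $L^p(\Omega)$ is $\norm{\cdot}_p$. For a random quantity $Y$, we write $Y=O(\epsilon)$ if $\norm{Y}_p\le C_p\epsilon$ for every $p<\infty$.

\begin{ass}\label{A1}
The maps $V_i\colon[0,T]\times\R^d\to\R^d$ are $C^\infty$ and satisfy $|V_i(t,x)|\le C(1+|x|)$. The curve $g$ is continuous on $[0,T]$ and $C^\infty$ on $(0,T]$.
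\end{ass}

Since the coefficients are locally Lipschitz with linear growth, \eqref{sve} has a unique continuous adapted solution, and $X_t=O(1)$ uniformly in $t$; see \cite{Zh}. The Burkholder--Davis--Gundy (BDG) inequality then gives
\begin{equation}\label{holder}
X_t-X_s=O(|t-s|^\kappa),\qquad s,t\in[T/2,T].
\end{equation}
These bounds depend on the coefficients only through the growth constant.

By a \emph{tree} $\tau$ we mean a finite rooted tree, with unordered children, in which each vertex $u$ has a type $i(u)\in\{0,\dots,r\}$. Vertices of type $0$ are \emph{drift vertices}, and must have at least one child. Their number is $m(\tau)$. The other vertices are \emph{noise vertices}. They are numbered $1,\dots,n(\tau)$, and the numbering is part of the tree. We put
\[
\#\tau=n(\tau)+m(\tau),\qquad |\tau|=Hn(\tau)+\beta m(\tau).
\]
Let $x$ be a curve in $\R^d$ and let $s=(s_u)_{u\in\tau}$ be a family of times. If the root $o$ carries the subtrees $\tau_1,\dots,\tau_l$, $l\ge0$, we define recursively
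\[
F_\tau[x](s)=D^lV_{i(o)}\big(s_o,x(s_o)\big)\big(F_{\tau_1}[x](s),\dots,F_{\tau_l}[x](s)\big).
\]
When $x\equiv y$ and all times equal $T$, we write $F_\tau(y)$. For $m\in\{0,1,\dots,\infty\}$, set
\begin{equation}\label{Em}
E_m(y)=\operatorname{span}\{F_\tau(y):m(\tau)\le m\}.
\end{equation}
Then $E_\infty(y)$ is the space $E(y)$ of Section \ref{intro}.

Let $\gamma_u=\beta$ for a drift vertex and $\gamma_u=\alpha$ for a noise vertex. Denote by $u^+$ the parent of $u$, with the convention $s_{o^+}=T$. The kernel of $\tau$ is
\[
K_\tau(s)=\prod_{u\in\tau}k_{\gamma_u}(s_{u^+}-s_u).
\]
We split $s=(t,s')$ into the noise times $t=(t_1,\dots,t_n)$ and the drift times $s'$. On the set where $K_\tau\neq0$, all drift times lie in $(\min_lt_l,T)$. Let $\Delta_\tau$ be the open set of those $t\in(-\infty,T)^n$ such that no three coordinates are equal, and $t_l<t_{l'}$ whenever $l$ is a descendant of $l'$. For $t\in\Delta_\tau$ and a function $a$ of all the times, define
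\[
w_\tau(t)=\int K_\tau(t,s')\,\dd s',\qquad \pi_t(\dd s')=\frac{K_\tau(t,s')}{w_\tau(t)}\,\dd s',\qquad \bar a(t)=\int a(t,s')\,\pi_t(\dd s').
\]
The average $\bar a$ can vanish identically even if $a$ is a nonzero polynomial. For this reason our estimates involve $\bar a$ rather than $a$.

\begin{lemma}\label{average}
On $\Delta_\tau$ we have $0<w_\tau<\infty$. If $a$ is continuous, then $w_\tau$ and $\bar a$ are continuous on $\Delta_\tau$.
\end{lemma}
\begin{proof}
Positivity is clear. Let $t$ vary in a compact subset of $\Delta_\tau$, and put $\nu=(1-\alpha)^+<\frac12$. Denote by $A(u)$ the set of noise vertices in the subtree rooted at $u$. Take the kernel factors of this subtree, including $k_{\gamma_u}(s-s_u)$, and integrate them over its drift times. We claim that the result is at most
\[
C\prod_{l\in A(u)}(s-t_l)^{-\nu}\,1_{\{s>t_*\}},\qquad s\le T,\quad t_*=\max_{l\in A(u)}t_l .
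\]
We argue by induction from the leaves. If $u$ is a noise vertex, its time is bounded away from the noise times below it, so its children contribute a bounded factor. If $u$ is a drift vertex, substitute $s_u=t_*+\theta(s-t_*)$. Then $s_u-t_l\ge\theta(s-t_l)$, and only the factors with the two largest $t_l$ can be unbounded. The claim follows from $\int_0^1(1-\theta)^{\beta-1}\theta^{-2\nu}\dd\theta<\infty$.

Hence $w_\tau$ is locally bounded. The same argument applies to $K_\tau^{1+\epsilon}$ for small $\epsilon>0$. By uniform integrability, $t\mapsto K_\tau(t,\cdot)$ is continuous in $L^1$.
\end{proof}

Now fix a window $I=[t_0,T]$ of length $\ell\le1$. Let $a$ be a finite sum of products $\prod_ua_u(s_u)$ of bounded, piecewise continuous, $\cF_{t_0}$-measurable functions on $I$. We set
\[
\cJ_\tau(a)=\int_{I^\tau}a(s)K_\tau(s)\prod_{u\in\tau}\dd W^{i(u)}_{s_u},
\]
where the It\^o and Lebesgue integrals are iterated from the leaves to the root. Next, suppose that $\tau'$ is obtained by grafting some trees onto the vertices of $\tau$, and let $a$ be as above for $\tau'$. We denote by $\cJ_{\tau'/\tau}(a)(s)$ the analogous integral over the new vertices only, with their kernel factors only, the times $s\in I^\tau$ being fixed. For a product $a$, this is a product of iterated integrals, one for each grafted tree. The BDG and H\"older inequalities give
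\begin{equation}\label{bdg}
\cJ_\tau(a)=O(\ell^{|\tau|}),\qquad \cJ_{\tau'/\tau}(a)(s)=O(\ell^{|\tau'|-|\tau|}).
\end{equation}

\begin{lemma}\label{wick}
Let $p$ be an even integer. Then
\[
\norm{\cJ_\tau(a)}_p\le C\ell^{|\tau|}\sup_{t\in\Delta_\tau}\norm{\bar a(t)}_p,\qquad
\sup_{t\in\Delta_\tau}\norm{\int\cJ_{\tau'/\tau}(a)\,\dd\pi_t}_p\le C\ell^{|\tau'|-|\tau|}\sup_{t'\in\Delta_{\tau'}}\norm{\bar a(t')}_p,
\]
where all times are restricted to $I$ and $C$ does not depend on $a$.
\end{lemma}
\begin{proof}
Given $\cF_{t_0}$, the expectation of a product of iterated integrals obeys Wick's rule. That is, we sum over the pairings of noise vertices of equal type, identify paired times, and integrate with respect to Lebesgue measure.

To verify this, replace $k_\alpha,k_\beta$ by smooth kernels vanishing near $0$. Each integrand then depends on the noise with a fixed delay. So the It\^o integrals are $L^p$ limits of the ordinary integrals along polygonal approximations of $W$, for which the rule is Isserlis' theorem. Now let the truncated kernels increase to $k_\alpha,k_\beta$. The iterated integrals converge in $L^p$ by BDG. The Wick integrals converge monotonically for $a=1$, and by dominated convergence in general.

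Apply the rule to $Y=\int\cJ_{\tau'/\tau}(a)\,\dd\pi_t$, and integrate first over the drift times of each of the $p$ copies of $\tau'$. This gives
\[
\E[Y^p\,|\,\cF_{t_0}]=\int\prod_{l=1}^p\bar a(t,t^l)\,\mathfrak m(\dd t^1,\dots,\dd t^p),
\]
where $t^l$ collects the new noise times of the $l$-th copy. The measure $\mathfrak m$ is positive, deterministic and independent of $a$. Since times are identified only in pairs, $(t,t^l)\in\Delta_{\tau'}$ holds $\mathfrak m$-a.e. Taking $a=1$ and using \eqref{bdg}, we see that the mass of $\mathfrak m$ is at most $C\ell^{p(|\tau'|-|\tau|)}$. H\"older's inequality yields the second bound. The first one is the case in which the fixed tree is empty.
\end{proof}

\begin{rem}\label{poly}
Let $Z$ be the projection of the white noise $\dot W$ onto a finite dimensional subspace of $L^2(I;\R^r)$ made of bounded functions. Let $\mathcal G$ be generated by $\cF_{t_0}$ and the Wiener integrals of the orthogonal complement. Then $Z$ is a standard Gaussian vector independent of $\mathcal G$. The integral $\cJ_\tau(a)$ is a polynomial in $Z$ of degree at most $n(\tau)$, with $\mathcal G$-measurable coefficients. Its part of degree $n(\tau)$ is obtained by replacing $\dd W_s$ by $Z(s)\,\dd s$. Indeed, this is evident for the approximations in the last proof, and it passes to the limit. By equivalence of norms on polynomials of bounded degree, the coefficients have $L^p$ norm at most $C\norm{\cJ_\tau(a)}_p$.
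\end{rem}

We denote by $X^{[t]}$ the solution of \eqref{sve} with the noise switched off after time $t$. It is an $\cF_t$-measurable curve on $[0,T]$, and $X^{[T]}=X$.

\begin{lemma}\label{expansion}
Suppose that the $V_i$ and all their derivatives are bounded on $I\times\R^d$. Let $x=X^{[t_0]}$ and $M\ge1$. Then
\begin{equation}\label{exp1}
X_T=x(T)+\sum_{\#\tau\le M}\frac1{n(\tau)!}\cJ_\tau(F_\tau[x])+O(\ell^{\kappa M}).
\end{equation}
Moreover, for every tree $\tau$, uniformly in $t_1\in I$ and $s\in I^\tau$,
\begin{equation}\label{exp2}
F_\tau[X^{[t_1]}](s)=F_\tau[x](s)+\sum_{\tau'}c_{\tau'}\cJ_{\tau'/\tau}(\mathbf 1F_{\tau'}[x])(s)+O(\ell^{\kappa M}).
\end{equation}
Here the sum is over finitely many graftings with $n(\tau')>n(\tau)$, the $c_{\tau'}$ are combinatorial constants, and $\mathbf 1$ is the indicator that all new noise times are at most $t_1$.
\end{lemma}
\begin{proof}
The difference $y=X^{[t_1]}-x$ satisfies
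\[
y(t)=\int_{t_0}^tk_\beta(t-s)\big[b(s,x+y)-b(s,x)\big]\dd s+\sum_i\int_{t_0}^{t\wedge t_1}k_\alpha(t-s)\sigma_i(s,x+y)\,\dd W_s^i .
\]
Both integrals map $O(\epsilon)$ to $O(\ell^\kappa\epsilon)$. In particular $y=O(\ell^\kappa)$. Apply Taylor's formula in $y$ and argue by induction on $M$. This expands $y(t)$ over the trees with at most $M$ vertices, with remainder $O(\ell^{\kappa M})$ uniformly in $t$. No drift leaves occur, since $b(s,x)$ has been subtracted.

An unnumbered tree appears with the inverse of the order of its automorphism group. This group acts freely on the numberings, because all leaves are numbered. This accounts for the factor $1/n(\tau)!$ in \eqref{exp1}. To obtain \eqref{exp2}, expand each factor $D^lV_i(s_u,x+y)$ of $F_\tau$ in powers of $y(s_u)$, and insert the expansion of $y$.
\end{proof}

\section{Tree forms and Gaussian oscillatory integrals}\label{sec_rank}
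In this section we shift time so that $T=0$. We write $\mathcal C=C([-1,0];\R^r)$, and $|\cdot|$ for the $L^2$ norm on $\mathcal C$. For a tree with $n$ noise vertices and a bounded real function $a$, define the $n$-linear form
\[
S_\tau(a)(h_1,\dots,h_n)=\int_{[-1,0]^\tau}a(s)K_\tau(s)\prod_{l=1}^nh_l^{i(l)}(t_l)\,\dd s,\qquad h_1,\dots,h_n\in\mathcal C .
\]
It depends on $a$ only through $\bar a$. The following condition on the kernels involves an order $m\in\{0,1,\dots,\infty\}$.

\begin{ass}[Non-resonance of order $m$]\label{A2}
We have $\alpha\notin\mathbb Z$. Moreover, $\alpha+l\beta\notin\mathbb Z$ and $l\beta\notin\mathbb Z$ for all integers $l$ with $1\le l\le m$.
\end{ass}

For $m=0$ there is no condition on $\beta$. For $\alpha=\beta$, the assumption holds with $m=\infty$ if $H$ is irrational, and with $m\le q-2$ if $\alpha=p/q$ in lowest terms.

\subsection{The rank of tree forms}
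We say that an $n$-linear form $S$ on $\mathcal C$ has \emph{infinite rank} if the following holds for every $N$. There are $N$-dimensional subspaces $L_1,\dots,L_{n-1}$ and a finite dimensional subspace $L_n$ such that $S(h_1,\dots,h_{n-1},\cdot)$ is nonzero on $L_n$ whenever $h_l\in L_l\setminus\{0\}$ for all $l<n$. For $n=1$ this simply means $S\ne0$.

\begin{prop}\label{rank}
Let Assumption \ref{A2} hold with order $m$, and fix $n\ge1$. For each tree with $n(\tau)=n$ and $m(\tau)\le m$, let $a_\tau$ be a function on $[-1,0]^\tau$ which is smooth near the origin, with $|a_\tau|\le C^{1+m(\tau)}$. Denote by $a_{\tau,k}$ its homogeneous Taylor term of degree $k$ at the origin. If $\bar a_{\tau,k}\not\equiv0$ for some $\tau$ and $k$, then $S=\sum_\tau S_\tau(a_\tau)$ has infinite rank.
\end{prop}
\begin{proof}
\emph{Step 1: a tree is determined by its exponents.} Recall the sets $A(u)\subset\{1,\dots,n\}$ from the proof of Lemma \ref{average}. For a nonempty set $A$, put
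\[
\gamma_\tau(A)=\sum_{u:\,A(u)=A}\gamma_u .
\]
The vertices with $A(u)=A$, if there are any, form a chain. All of them except the lowest are drift vertices with a single child. Let $l$ be the number of drift vertices in the chain. If $A$ is the union of the smaller sets $A(u')$ contained in it, the lowest vertex is a drift vertex and $\gamma_\tau(A)=l\beta$. Otherwise the lowest vertex is the noise vertex missing from that union, and $\gamma_\tau(A)=\alpha+l\beta$.

By Assumption \ref{A2}, the sets $A(u)$ are exactly those with $\gamma_\tau(A)\notin\mathbb Z$, and $l$ can be read from $\gamma_\tau(A)$ modulo $\mathbb Z$. So, once the types $i(1),\dots,i(n)$ are given, $\tau$ is determined by the function $\gamma_\tau$ modulo $\mathbb Z$.

There are fewer than $2n$ chains. Hence there are at most $C(1+l)^{2n}$ trees with $m(\tau)=l$, and each contains a chain with at least $l/(2n)$ drift vertices. Since $\int_0^1k_{j\beta}=1/\Gamma(1+j\beta)$, the series defining $S$ converges also when $m=\infty$.

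\emph{Step 2: the principal symbol.} Choose types $i(1),\dots,i(n)$ for which some $\bar a_{\tau,k}$ is nonzero, and keep only the trees with these types. Integrating from the leaves, we find
\[
\int K_\tau(s)\,e^{\sum_u\zeta_us_u}\,\dd s=\prod_u\Big(\sum_{u'\text{ in the subtree of }u}\zeta_{u'}\Big)^{-\gamma_u},
\]
provided that the sums on the right are positive. Apply the operator $a_{\tau,k}(\partial_\zeta)$, and set $\zeta_u=0$ at the drift vertices. With $z_A=\sum_{l\in A}z_l$, we obtain
\begin{equation}\label{laplace}
\int w_\tau(t)\bar a_{\tau,k}(t)e^{z\cdot t}\,\dd t=R_{\tau,k}(z)\prod_Az_A^{-\gamma_\tau(A)},\qquad z\in(0,\infty)^n,
\end{equation}
where $R_{\tau,k}$ is a polynomial in the variables $1/z_A$. The function \eqref{laplace} is homogeneous of degree $-(n\alpha+m(\tau)\beta+k)$. By Lemma \ref{average} and the injectivity of the Laplace transform, $R_{\tau,k}\ne0$ if and only if $\bar a_{\tau,k}\not\equiv0$.

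Let $\theta$ be the least value of $n\alpha+m(\tau)\beta+k$ among the nonzero terms. Let $\Psi$ be the sum of the terms \eqref{laplace} with this value; each tree contributes at most once. With $(e_i)$ the canonical basis of $\R^r$, we have
\begin{equation}\label{symbol}
\lim_{\lambda\to\infty}\lambda^\theta S\big(e^{\lambda z_1\cdot}e_{i(1)},\dots,e^{\lambda z_n\cdot}e_{i(n)}\big)=\Psi(z).
\end{equation}
Indeed, a Taylor remainder of order $k$ contributes at most $C\lambda^{-k}$ to $S$. Extending a polynomial term from $[-1,0]$ to $(-\infty,0]$ causes an exponentially small error. Finally, the trees with $m(\tau)\ge l_0$ contribute at most $C\sum_{l\ge l_0}(1+l)^{2n}(C\lambda^{-\beta})^l$.

Under analytic continuation around the complex hyperplane $\{z_A=0\}$, the term of $\Psi$ indexed by $\tau$ is multiplied by $e^{-2\pi\ii\gamma_\tau(A)}$. By Step 1, different trees give different characters of the fundamental group of the complement of these hyperplanes. So the terms are linearly independent, and $\Psi\not\equiv0$. This settles the case $n=1$.

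\emph{Step 3: the rank.} Let $n\ge2$. Choose positive numbers $z_l^1,\dots,z_l^N$ for each $l<n$. For $\mathbf j\in\{1,\dots,N\}^{n-1}$, put
\[
\Psi_{\mathbf j}(\zeta)=\Psi\big(z_1^{j_1},\dots,z_{n-1}^{j_{n-1}},\zeta\big),\qquad c_{\mathbf j}=z_1^{j_1}+\dots+z_{n-1}^{j_{n-1}}.
\]
For almost every choice, the $c_{\mathbf j}$ are distinct and no $\Psi_{\mathbf j}$ vanishes identically. Continued through the upper half-plane, $\Psi_{\mathbf j}$ is holomorphic near every point of $(-\infty,-c_{\mathbf j})$. Near $-c_{\mathbf j}$, it is a finite sum of meromorphic functions multiplied by powers $(\zeta+c_{\mathbf j})^{-\gamma}$, where $\gamma=\gamma_\tau(\{1,\dots,n\})\notin\mathbb Z$. The monodromy around $-c_{\mathbf j}$ does not have the eigenvalue $1$ on such sums. Hence $\Psi_{\mathbf j}$ is not holomorphic at $-c_{\mathbf j}$.

Looking at the largest $c_{\mathbf j}$ in a linear relation, we conclude that the $\Psi_{\mathbf j}$ are linearly independent. So there are $N^{n-1}$ positive numbers $\zeta_k$ for which the matrix $(\Psi_{\mathbf j}(\zeta_k))$ is invertible. Let $L_1,\dots,L_n$ be spanned by the corresponding exponentials in \eqref{symbol}, with $\lambda$ large. Then $S$ induces an injective map from $L_1\otimes\dots\otimes L_{n-1}$ to the dual of $L_n$, which is more than required.
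\end{proof}

\begin{cor}\label{uniform}
Let $\mathcal S$ be a finite dimensional normed space of $n$-linear forms whose nonzero elements have infinite rank, and let $N\ge1$. There are a finite dimensional space $\cH\subset\mathcal C$ and $c>0$ with the following property. For each $S\in\mathcal S$ there are $N$-dimensional subspaces $L_1,\dots,L_{n-1}\subset\cH$ such that, with $\Lambda=c\norm S$,
\begin{equation}\label{lower}
\sup_{h\in\cH,\,|h|=1}|S(h_1,\dots,h_{n-1},h)|\ge\Lambda\,|h_1|\cdots|h_{n-1}|,\qquad h_l\in L_l .
\end{equation}
\end{cor}
\begin{proof}
For a single form, \eqref{lower} holds with some $\Lambda>0$ by compactness of the unit spheres of the $L_l$. It persists, with $\Lambda/2$, for nearby forms. Cover the unit sphere of $\mathcal S$ by finitely many such neighbourhoods, and let $\cH$ be the sum of all the subspaces involved.
\end{proof}

\subsection{The oscillatory estimate}
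For a polynomial $P$ on a Euclidean space, we denote by $P_k$ its homogeneous part of degree $k$, and by $|P|$ its supremum on the unit ball.

\begin{lemma}\label{osc}
Let $Z$ be a standard Gaussian vector in a Euclidean space $\cH$. Let $P,Q$ be polynomials of degree at most $q$, with $P$ real, and let $\Lambda\ge1\ge\rho>0$. Suppose that $S=D^nP_n$ satisfies \eqref{lower} for some $N$-dimensional subspaces, and that $|P_k|\le\rho\Lambda$ for all $k>n$. Then
\[
\big|\E\big[Q(Z)e^{\ii P(Z)}\big]\big|\le C|Q|\big(\Lambda^{-c_nN}+\rho^N\big),\qquad c_n=\frac{2^{-n-1}}{2n+1},
\]
where $C$ depends only on $q$, $N$ and $\dim\cH$.
\end{lemma}
\begin{proof}
Suppose first that $\deg P\le n$. We show that
\begin{equation}\label{top}
\big|\E\big[Q(Z)e^{\ii P(Z)}\big]\big|\le C|Q|\Lambda^{-N2^{-n-1}}.
\end{equation}
For $n=1$ this follows by integration by parts, so let $n\ge2$. Take first $Q=1$. Write $Z=n^{-1/2}(Z_1+\dots+Z_n)$ with independent standard Gaussian vectors, and put $L_n=\cH$. Condition on the component of each $Z_l$ orthogonal to $L_l$, and apply the Cauchy--Schwarz inequality once for each $l$. This gives
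\[
\big|\E e^{\ii P(Z)}\big|^{2^n}\le\E\exp\big(\ii n^{-n/2}S(U_1,\dots,U_n)\big)\le\E\exp\Big(-n^{-n}\Lambda^2\prod_{l<n}|U_l|^2\Big)\le C\Lambda^{-N/2}.
\]
Here the $U_l$ are independent centered Gaussian vectors in $L_l$ with covariance twice the identity. We have integrated in $U_n$, and then used $\E|U_l|^{-N/2}<\infty$.

This bound is unaffected by adding a linear function to $P$. For general $Q$, write the product of $Q$ and the density of $Z$ as the product of a Schwartz function $\psi$ and the density of $\sqrt2Z$. Then $\int|\hat\psi|\le C|Q|$, and Fourier inversion gives \eqref{top}.

In the general case, write $Z=Y+\epsilon Z'$, where $\epsilon=\Lambda^{-2/(2n+1)}$, $Z'$ is standard Gaussian and $Y$ is an independent Gaussian vector. Outside an event of probability at most $C\rho^{2N}$, we have
\[
\norm{D^nP(Y)-S}\le\Lambda/2,\qquad \norm{D^kP(Y)}\le\Lambda\quad\text{for }k>n .
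\]
The exceptional event contributes at most $C|Q|\rho^N$. On its complement, condition on $Y$ and split $P(Y+\epsilon z)=P'(z)+P''(z)$, where $P'$ collects the degrees up to $n$. Then $D^nP'$ satisfies \eqref{lower} with constant $\frac12\Lambda^{1/(2n+1)}$, while $|P''|\le C\Lambda^{-1/(2n+1)}$. Replace $e^{\ii P''}$ by $\sum_{k<N}(\ii P'')^k/k!$, at the cost of $C|Q|\Lambda^{-N/(2n+1)}$. Absorb this polynomial into $Q$ and apply \eqref{top}.
\end{proof}

\section{The H\"ormander theorem}\label{sec_main}
Recall the spaces $E_m(y)$ defined in \eqref{Em}. We can now prove our main result.

\begin{theorem}\label{main}
Let Assumption \ref{A1} hold, and let Assumption \ref{A2} hold with order $m\in\{0,1,\dots,\infty\}$. Then the law of $X_T$ has a $C^\infty$ density on the open set
\[
U=\{y\in\R^d:E_m(y)=\R^d\}.
\]
More precisely, for every $\chi\in C_c^\infty(U)$ and every $N$,
\begin{equation}\label{decay}
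\big|\E\big[\chi(X_T)e^{\ii\langle\xi,X_T\rangle}\big]\big|\le C(1+|\xi|)^{-N},\qquad\xi\in\R^d .
\end{equation}
The constant depends on $g$ only through bounds on $\sup|g|$ and on finitely many derivatives of $g$ in $[T/2,T]$.
\end{theorem}
\begin{proof}
It suffices to prove \eqref{decay} for large $|\xi|$. Let $\cK\subset U$ be a compact neighbourhood of the support of $\chi$. By compactness we may assume that $m<\infty$, and there are $n_*\ge1$ and $c_0>0$ such that
\begin{equation}\label{span}
\max_{n(\tau)\le n_*,\ m(\tau)\le m}|\langle v,F_\tau(y)\rangle|\ge c_0,\qquad y\in\cK,\ |v|=1 .
\end{equation}

\emph{Step 1: parameters and localization.} Let $\eta=\min\{H/5,\beta/(n_*+3)\}$, and let $J$ be the least integer with $J\eta>\beta m+\eta n_*$. Then $J>n_*$ and
\begin{equation}\label{Jeta}
\beta m+\eta n_*<J\eta\le\beta(m+1)-2\eta .
\end{equation}
Let $\cT$ be the finite set of trees with $n(\tau)\le J$ and $m(\tau)\le m$. Choose $\epsilon>0$ such that $\epsilon J|\tau|\le\eta$ for all $\tau\in\cT$, and then an integer $q$ with $\epsilon q\ge(J+2)\eta$. Define $v$ and $\delta$ by
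\[
v=\xi/|\xi|,\qquad|\xi|=\delta^{-J(H+\eta)-1}.
\]
We use the nested windows $I_j=[T_j,T]$ of length $\delta^{1+j\epsilon}$, for $j=0,\dots,J$. An event is called \emph{negligible} if its probability is bounded by $C_N\delta^N$ for every $N$. All estimates below are uniform in $v$, and $\delta$ is small.

For times in $I_0$ only, multiply the coefficients by a fixed function in $C_c^\infty(\R^d)$ equal to $1$ near $\cK$. The old and the new solution coincide if either of them stays in $\cK$ during $I_0$. Both satisfy \eqref{holder}. Hence $\chi(X_T)e^{\ii\langle\xi,X_T\rangle}$ changes only on a negligible event. From now on, the coefficients and their derivatives are bounded on $I_0\times\R^d$.

Set $x^j=X^{[T_j]}$ and $a^j_\tau=\langle v,F_\tau[x^j]\rangle$. For $j<J$, let $\ell_j=\delta^{1+(j+1)\epsilon}$ be the length of $I_{j+1}$. Let $f^j_\tau$ be the Taylor polynomial of degree $q$ of $s\mapsto a^j_\tau(T+\ell_js)$ at the origin. It is $\cF_{T_j}$-measurable, and Lemma \ref{smooth} in Appendix \ref{app} gives
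\begin{equation}\label{taylor}
\sup_{s\in[-1,0]^\tau}\big|a^j_\tau(T+\ell_js)-f^j_\tau(s)\big|=O(\delta^{\epsilon q})=O(\delta^{(J+2)\eta}).
\end{equation}
For a polynomial $f$, let $[f]_\tau$ be the supremum of $|\bar f|$ over $\Delta_\tau\cap[-1,0]^{n(\tau)}$, the terminal time being $0$. Letting the noise times tend to $0$, we see that $[f]_\tau\ge|f(0)|$.

\emph{Step 2: choice of the window.} Define the thresholds
\[
\Theta_j(\tau)=\delta^{\,j\eta-\beta m(\tau)-\eta n(\tau)}.
\]
By \eqref{Jeta}, $\Theta_j(\tau)\ge1$ whenever $\tau\notin\cT$ and $j\le J$. Define the events
\[
B_0=\Omega,\qquad B_{j+1}=B_j\cap\big\{[f^j_\tau]_\tau\le\Theta_{j+1}(\tau)\text{ for all }\tau\in\cT\big\}\in\cF_{T_j}.
\]
We claim that, for every tree $\tau$ and every $j\le J$,
\begin{equation}\label{claim}
1_{B_j}\,\bar a^j_\tau(t)=O(\Theta_j(\tau)),\qquad\text{uniformly in }t\in\Delta_\tau\cap I_j^{n(\tau)} .
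\end{equation}
Since $a^j_\tau$ is bounded, this is trivial if $j=0$ or $\tau\notin\cT$. Assume that it holds for $j$, and take $\tau\in\cT$ and $t\in\Delta_\tau\cap I_{j+1}^{n(\tau)}$. By \eqref{taylor} and the definition of $B_{j+1}$,
\[
1_{B_{j+1}}\bar a^j_\tau(t)=O(\Theta_{j+1}(\tau)).
\]
To pass from $a^j_\tau$ to $a^{j+1}_\tau$, apply \eqref{exp2} on $I_j$ with $t_1=T_{j+1}$ and $\kappa M\ge J\eta$, and integrate with respect to $\pi_t$. The remainder is $O(\Theta_{j+1}(\tau))$. The indicators $1_{B_j}$ and $\mathbf 1$ do not depend on the drift times, so they factor out of the averages. By Lemma \ref{wick} and the induction hypothesis, the term indexed by $\tau'$, multiplied by $1_{B_j}$, is of order
\[
\delta^{|\tau'|-|\tau|}\Theta_j(\tau')=\delta^{(H-\eta)(n(\tau')-n(\tau))}\Theta_j(\tau)\le\Theta_{j+1}(\tau).
\]
This proves \eqref{claim}.

On $B_J$ we have $|\langle v,F_\tau(x^{J-1}(T))\rangle|=|f^{J-1}_\tau(0)|\le\Theta_J(\tau)$ for all $\tau\in\cT$. For the trees in \eqref{span}, $\Theta_J(\tau)$ tends to $0$ with $\delta$, by \eqref{Jeta}. Therefore $x^{J-1}(T)\notin\cK$ on $B_J$. Since $X_T-x^{J-1}(T)=O(\delta^\kappa)$, the event $B_J\cap\{\chi(X_T)\ne0\}$ is negligible.

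For $0\le j<J$ and $1\le n\le J$, let $G_{j,n}\in\cF_{T_j}$ be the part of $B_j\setminus B_{j+1}$ on which $n$ is the least value of $n(\tau)$ among the trees $\tau\in\cT$ with $[f^j_\tau]_\tau>\Theta_{j+1}(\tau)$. These events partition the complement of $B_J$. It remains to estimate
\begin{equation}\label{piece}
\E\big[1_{G_{j,n}}\chi(X_T)e^{\ii\langle\xi,X_T\rangle}\big].
\end{equation}

\emph{Step 3: the dominant form.} Fix $j$, $n$ and $N$. Let $\mathcal S$ be the space of forms $\sum_\tau S_\tau(f_\tau)$, where $\tau$ ranges over the trees in $\cT$ with $n(\tau)=n$, and the $f_\tau$ are polynomials of degree at most $q$. By Proposition \ref{rank}, such a form vanishes if and only if all $[f_\tau]_\tau$ vanish, and otherwise it has infinite rank. In particular $\max_\tau[f_\tau]_\tau$ is a norm on $\mathcal S$. Let $\cH$ and $c$ be given by Corollary \ref{uniform}. Consider the random form
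\[
S=\sum_{\tau\in\cT,\ n(\tau)=n}\ell_j^{|\tau|}S_\tau(f^j_\tau)\in\mathcal S .
\]
By the choice of $\epsilon$, we have $\ell_j^{|\tau|}\ge\delta^{|\tau|+\eta}$. So, on $G_{j,n}$,
\begin{equation}\label{mu}
\norm S\ge\mu:=\delta^{(j+2)\eta+(H-\eta)n}\ge\delta^{J\eta+Hn}.
\end{equation}
In particular $|\xi|\mu\ge\delta^{-1}$.

Embed $\cH$ isometrically in $L^2(I_{j+1};\R^r)\subset L^2(I_j;\R^r)$ by $h\mapsto\ell_j^{-1/2}h((\cdot-T)/\ell_j)$. Let $Z$ and $\mathcal G$ be as in Remark \ref{poly}, for the window $I_j$. Let $Y$ be the expansion \eqref{exp1} of $X_T$ on $I_j$, without its remainder. Put $P=\langle v,Y\rangle$, and let $Q$ be the Taylor polynomial of order $M$ of $\chi$ at $x^j(T)$, evaluated at $Y$. For $M$ large enough, $Y$ includes all trees of $\cT$, and \eqref{piece} differs from $\E[1_{G_{j,n}}Qe^{\ii|\xi|P}]$ by at most $C\delta^N$. Both $P$ and $Q$ are polynomials in $Z$ with $\mathcal G$-measurable coefficients, and $|Q|=O(1)$.

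We examine the parts of $P$ of degree at least $n$, using Remark \ref{poly}. Trees with $n(\tau)<n$ do not contribute to them. The other trees fall into three classes.
\begin{itemize}
\item If $n(\tau)>n$, then Lemma \ref{wick}, \eqref{claim} and $H\ge5\eta$ give
\[
1_{B_j}\cJ_\tau(a^j_\tau)=O\big(\delta^{j\eta+(H-\eta)n(\tau)}\big)=O(\mu\delta^{2\eta}).
\]
\item If $n(\tau)=n$ and $m(\tau)>m$, then \eqref{bdg}, \eqref{Jeta} and \eqref{mu} give
\[
\cJ_\tau(a^j_\tau)=O\big(\delta^{Hn+\beta(m+1)}\big)=O(\mu\delta^{2\eta}).
\]
\item The trees with $n(\tau)=n$ and $m(\tau)\le m$ contribute to $D^nP_n$ the form $\sum_\tau\ell_j^{|\tau|}S_\tau(a^j_\tau(T+\ell_j\cdot))$. It is symmetric, as the sum runs over all numberings. By \eqref{taylor} and \eqref{mu}, it differs from $S$ on $\cH$ by $O(\mu\delta^{2\eta})$.
\end{itemize}
Consequently, on $G_{j,n}$ and outside a negligible event in $\mathcal G$,
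\[
\norm{D^nP_n-S|_{\cH}}\le\mu\delta^\eta,\qquad|P_k|\le\mu\delta^\eta\quad\text{for }k>n .
\]
Conditionally on $\mathcal G$, we apply Lemma \ref{osc} to $|\xi|P$, with $\Lambda=c|\xi|\mu/2$ and $\rho=2\delta^\eta/c$. This bounds the modulus of \eqref{piece} by
\[
C\big(\delta^{c_nN}+\delta^{\eta N}+\delta^N\big).
\]
The numbers $c_n$, $\eta$ and $J$ do not depend on $N$, which is arbitrary. This proves \eqref{decay}.
\end{proof}

We return to the Kolmogorov equation. Fix $t<T$, and call a curve \emph{regular} if it is continuous on $[t,T]$ and smooth on $(t,T]$. For a regular curve $\phi$, let $X^{t,\phi}$ solve \eqref{sve} with $g=\phi$ and with the integrals starting at $t$. Set
\[
u(t,\phi)=\E\big[f(X^{t,\phi}_T)\big].
\]
This is the probabilistic formula used in \cite{BF} to solve the Kolmogorov equation, applied to the terminal datum $\Phi(w)=f(w(T))$.

\begin{cor}\label{kolm}
In the setting of Theorem \ref{main}, suppose that all spatial derivatives of positive order of the $V_i$ are bounded. Let $f$ be a bounded Borel function vanishing outside a compact set $\cK\subset U$. For all regular curves $\phi,\psi$, the map $z\mapsto u(t,\phi+z\psi)$ is $C^\infty$, and
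\[
\sup_{|z|\le1}\big|\partial_z^lu(t,\phi+z\psi)\big|\le C\int_{\cK}|f(y)|\,\dd y,\qquad l\ge0,
\]
where $C$ does not depend on $f$.
\end{cor}
\begin{proof}
Take $\chi\in C_c^\infty(U)$ equal to $1$ on $\cK$. Let $\varphi(z,\xi)$ be the expectation in \eqref{decay} for $X^{t,\phi+z\psi}$. By Theorem \ref{main}, it decays rapidly in $\xi$, uniformly in $|z|\le1$. The variational equations give $\partial_z^lX_T^{t,\phi+z\psi}=O(1)$, whence $|\partial_z^l\varphi|\le C(1+|\xi|)^l$. On $[-1,1]$ we have the interpolation inequality
\[
\sup|\partial_z^l\varphi|\le C\sup|\varphi|+C\big(\sup|\varphi|\big)^{1/2}\big(\sup|\partial_z^{2l}\varphi|\big)^{1/2}.
\]
So every $\partial_z^l\varphi$ decays rapidly in $\xi$. By Fourier inversion, the product of $\chi$ and the density is jointly smooth in $(z,y)$, and the claim follows.
\end{proof}

\begin{rem}
The derivative of $F_\tau$ in the direction $\sigma_i$ is a sum of terms $F_{\tau'}$, where $\tau'$ has one more noise vertex. Hence $E_0(y)$ contains all iterated Lie brackets of $\sigma_1,\dots,\sigma_r$. The strong H\"ormander condition therefore implies a smooth density for every $\beta>0$ and every non-integer $\alpha>\frac12$. For constant $\sigma$, as in \cite{BF}, the space $E_m(y)$ contains the Kalman vectors $Db(T,y)^l\sigma_i$ for $l\le m$, and $E_1(y)$ contains all the vectors $D^lb(T,y)(\sigma_{i_1},\dots,\sigma_{i_l})$ with $l\ge1$.
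\end{rem}

\begin{ex}\label{ex_gain}
Let $d=2$, $r=1$, $g=0$, $b=0$ and $\sigma(x)=(1,x_1)$. Since $D\sigma\,\sigma=(0,1)$, we have $E_0(y)=\R^2$ for all $y$. So $X_T$ has a smooth density for every $H\in(0,1)\setminus\{\frac12\}$. For $H=\frac12$, it lies on the parabola $2x_2=x_1^2-T$.
\end{ex}

\begin{ex}\label{ex_par}
Drift leaves cannot be allowed in \eqref{Em}. Let $\beta\ne1$ and $c=\Gamma(1+\beta)^2/\Gamma(1+2\beta)$, so that $c\ne\frac12$. Take $d=r=2$, $g=0$ and
\[
b(x)=(1,x_1),\qquad\sigma_i(x)=\sin(x_2-cx_1^2)\,e_i .
\]
The first two derivatives of $x_2-cx_1^2$ along $b$ are $(1-2c)x_1$ and $1-2c$. Hence the classical parabolic H\"ormander condition holds at every point. Nevertheless, the solution is the deterministic curve $(k_{1+\beta}(t),k_{1+2\beta}(t))$, along which $\sigma$ vanishes.
\end{ex}

\begin{ex}\label{ex_res}
Assumption \ref{A2} cannot be dropped. Let $\beta=p/q$, $d=q+1$, $r=1$, $g=0$ and
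\[
b(x)=(0,x_1,\dots,x_q),\qquad\sigma(t)=e_1-\frac{\Gamma(\alpha)}{\Gamma(\alpha+p)}(T-t)^pe_{q+1}.
\]
Then $E_q(y)=\R^d$ for all $y$. However, convolving $k_\alpha$ with $q$ copies of $k_\beta$ gives $k_{\alpha+p}$, and so $X^{q+1}_T=0$.
\end{ex}

\section{Equations with analytic coefficients}\label{sec_an}
In this section we characterize the existence of a density for analytic equations.

\begin{ass}\label{A3}
The $V_i$ are real analytic and independent of time, and $g\equiv x_0$. Moreover, one of the following holds:
\begin{itemize}
\item[(a)] the $\sigma_i$ are constant, and $x=f+k_\beta*b(x)$ has a global solution for every continuous curve $f$;
\item[(b)] the $V_i$ are globally Lipschitz.
\end{itemize}
\end{ass}

Here $*$ denotes convolution on $[0,\infty)$. We identify $\mathcal C$ with $C([0,1];\R^r)$. For $\lambda,\epsilon\in\R$ and $h\in\mathcal C$, let $X^{\lambda,\epsilon,h}$ solve \eqref{sve} on $[0,1]$, with $b$ replaced by $\lambda b$ and $\dd W_s$ replaced by $\epsilon\,\dd W_s+h(s)\,\dd s$. In case (a) we only consider $\lambda>0$. By Brownian scaling,
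\begin{equation}\label{scaling}
X_T\ \text{ has the same law as }\ X_1^{T^\beta,T^H,0}.
\end{equation}

\begin{lemma}\label{version}
Under Assumption \ref{A3}, for every finite dimensional $\cH\subset\mathcal C$, the field $X_1^{\lambda,\epsilon,h}$ has a version which is real analytic in $\lambda$, $\epsilon$ and $h\in\cH$ jointly.
\end{lemma}
\begin{proof}
In case (a), the equation is solved pathwise. Its linearization is a linear Volterra equation, hence invertible. The analytic implicit function theorem shows that the solution depends analytically on $\lambda$ and on the forcing curve $f$.

In case (b), write $\zeta=(\lambda,\epsilon,h)$. Kolmogorov's criterion gives a version which is continuous in $(\zeta,t)$. Given $R$, choose smooth, compactly supported coefficients on $\mathbb C^d$ which extend the $V_i$ holomorphically to a neighbourhood $\mathcal O$ of the closed real ball of radius $R$. Let $\tilde X^\zeta$ be the corresponding solution, for complex $\zeta$. By Kolmogorov's criterion applied to difference quotients, it has a version which is $C^1$ in $\zeta$ with values in continuous paths.

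Up to the exit time from $\mathcal O$, the derivative $\partial_{\bar\zeta}\tilde X^\zeta$ solves a homogeneous linear Volterra equation with bounded coefficients, so it vanishes. Almost surely this holds for all rational $\zeta$. By continuity, $\tilde X_1^\zeta$ is holomorphic on the open set of those $\zeta$ whose path stays in $\mathcal O$. For real $\zeta$ with $\sup_t|X^\zeta_t|<R$, we have $\tilde X^\zeta=X^\zeta$. We conclude by letting $R\to\infty$.
\end{proof}

\begin{prop}\label{hull}
Let Assumption \ref{A3} hold, and let Assumption \ref{A2} hold with $m=\infty$. For every $\lambda$ there is an affine subspace $\mathcal A_\lambda\subset\R^d$ with the following properties.
\begin{itemize}
\item[(i)] For every $\epsilon$, we have $X_1^{\lambda,\epsilon,0}\in\mathcal A_\lambda$ almost surely.
\item[(ii)] There is a finite dimensional $\cH\subset\mathcal C$ such that the deterministic map $\cH\ni h\mapsto X_1^{\lambda,0,h}$ has rank at least $\dim\mathcal A_\lambda$ at some point $h_0$.
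\end{itemize}
\end{prop}
\begin{proof}
Let $x=X^{\lambda,0,0}$. By scaling, $x(t)=X_1^{\lambda t^\beta,0,0}$, so $x$ is analytic for $t>0$. For $v\in\R^d$, put $a_\tau=\langle v,F_\tau[x]\rangle$, computed with the drift $\lambda b$. Differentiate the equation $n$ times at $(\epsilon,h)=(0,0)$, and solve the resulting linear equations by their Neumann series. This gives
\begin{equation}\label{derivs}
\partial_\epsilon^n\langle v,X_1\rangle=\sum_{n(\tau)=n}\cJ_\tau(a_\tau),\qquad S^v_n:=D_h^n\langle v,X_1\rangle=\sum_{n(\tau)=n}S_\tau(a_\tau).
\end{equation}
A vertex has at most $n$ children, so $|a_\tau|\le C^{1+m(\tau)}$. Both series converge by Step 1 of the proof of Proposition \ref{rank}.

Let $a_{\tau,k}$ be the homogeneous Taylor terms of $a_\tau$ at $(1,\dots,1)$. For $t\in\Delta_\tau\cap(0,1)^n$, the function
\[
\theta\mapsto\int a_\tau\big(1+\theta(t-1),\,1+\theta(s'-1)\big)\,\pi_t(\dd s')
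\]
is analytic on $[0,1]$. Its Taylor coefficients at $0$ are the numbers $\bar a_{\tau,k}(t)$, and its value at $1$ is $\bar a_\tau(t)$. Proposition \ref{rank} therefore yields the following alternative: either $S_n^v$ has infinite rank, or $\bar a_\tau\equiv0$ for all trees with $n(\tau)=n$, in which case $S^v_n=0$.

Define the decreasing subspaces
\[
\mathcal N_0=\R^d,\qquad\mathcal N_n=\{v:S^v_1=0,\dots,S^v_n=0\},\qquad\mathcal N=\bigcap_n\mathcal N_n,
\]
and set $\mathcal A_\lambda=x(1)+\mathcal N^\perp$. If $v\in\mathcal N$, then all $\bar a_\tau$ vanish. By Lemma \ref{wick} and \eqref{derivs}, so do all the derivatives of $\epsilon\mapsto\langle v,X_1^{\lambda,\epsilon,0}\rangle$ at $0$. Lemma \ref{version} then gives (i).

For (ii), choose for each $n\ge1$ a basis of a complement of $\mathcal N_n$ in $\mathcal N_{n-1}$. Together these give vectors $v_1,\dots,v_e$, where $e=\dim\mathcal A_\lambda$; we may assume $e\ge1$. Let $n_i$ be the level of $v_i$, and put $Q_i(h)=S^{v_i}_{n_i}(h,\dots,h)/n_i!$. Every nontrivial combination of the forms $S_n^{v_i}$ with $n_i=n$ has infinite rank. Given $N$, let $\cH$ be the sum, over the finitely many levels, of the spaces provided by Corollary \ref{uniform}. Let $Z$ be a standard Gaussian vector in $\cH$.

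For large $\xi\in\R^e$, let $\xi^{(n)}$ be the block of coordinates of level $n$, and let $\bar n=\max_in_i$. Choose $n$ maximizing $|\xi^{(n)}|\,|\xi|^{n/(2\bar n)}$. Then
\[
|\xi^{(n)}|\ge c|\xi|^{1/2},\qquad|\xi^{(k)}|\le|\xi|^{-1/(2\bar n)}|\xi^{(n)}|\quad\text{for }k>n .
\]
Apply Lemma \ref{osc} to $\sum_i\xi_iQ_i$. For $N$ large, it shows that the characteristic function of $(Q_1,\dots,Q_e)(Z)$ is integrable. So the image of $(Q_1,\dots,Q_e)$ has positive measure, and by Sard's theorem this map has rank $e$ somewhere on $\cH$. Finally, as $\theta\to0$, the function $\theta^{-n_i}\langle v_i,X_1^{\lambda,0,\theta h}-x(1)\rangle$ converges to $Q_i(h)$ together with its first derivatives in $h$. This proves (ii).
\end{proof}

\begin{theorem}\label{analytic}
Let Assumption \ref{A3} hold, and let Assumption \ref{A2} hold with $m=\infty$. In case (b), suppose also that $\beta/H$ is irrational. Then the law of $X_T$ is absolutely continuous with respect to Lebesgue measure on the affine hull of its support. This holds for every $T>0$ in case (a), and for all but countably many $T>0$ in case (b).

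In particular, for such $T$, the vector $X_T$ has a density in $\R^d$ if and only if it is not almost surely contained in an affine hyperplane.
\end{theorem}
\noindent When $\alpha=\beta$, the conditions on the exponents reduce to $H\notin\mathbb Q$.
\begin{proof}
We begin with an observation. Fix $\lambda$, $\epsilon\ne0$ and a finite dimensional $\cH\subset\mathcal C$. Let $\Omega_\cH$ be the event that the analytic map $\cH\ni h\mapsto X_1^{\lambda,\epsilon,h}$ has rank at least $\dim\mathcal A_\lambda$ somewhere. By the Cameron--Martin theorem, translating $h$ replaces the law of this random map by an equivalent one, and it does not affect $\Omega_\cH$. By Proposition \ref{hull}(i) and continuity, the map almost surely takes values in $\mathcal A_\lambda$.

On $\Omega_\cH$ it is therefore a submersion into $\mathcal A_\lambda$ at almost every point. So the preimage of a null Borel set $B\subset\mathcal A_\lambda$ is null. By Fubini's theorem, $\PP(\Omega_\cH,\,X_1^{\lambda,\epsilon,h}\in B)=0$ for some $h$, and hence for $h=0$:
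\begin{equation}\label{null}
\PP\big(\Omega_\cH,\ X_1^{\lambda,\epsilon,0}\in B\big)=0 .
\end{equation}
In view of \eqref{scaling} and \eqref{null}, it suffices to show that countably many events $\Omega_\cH$ cover almost all of $\Omega$ when $(\lambda,\epsilon)=(T^\beta,T^H)$.

\emph{Case (a).} Take $\cH$ and $h_0$ from Proposition \ref{hull}(ii). Let $\cH_k\supset\cH$ be increasing finite dimensional spaces whose union is uniformly dense in $\mathcal C$. The curves $k_\alpha*h$ are dense among the continuous curves starting at $0$. So, for almost every $\omega$, there is $h\in\bigcup_k\cH_k$ for which
\[
\epsilon\int_0^\cdot k_\alpha(\cdot-s)\,\dd W_s+k_\alpha*h
\]
is as close to $k_\alpha*h_0$ as we wish. The solution is a $C^1$ function of the forcing curve, and the rank is lower semicontinuous. Hence $\omega\in\Omega_{\cH_k}$ for some $k$.

\emph{Case (b).} Choose $\lambda_0$ for which $e=\dim\mathcal A_{\lambda_0}$ is maximal; we may assume $e\ge1$. Take $\cH$ and $h_0$ from Proposition \ref{hull}(ii) for $\lambda_0$. Let $M(\lambda,\epsilon)$ be the sum of the squares of the $e\times e$ minors of the derivative of $h\mapsto X_1^{\lambda,\epsilon,h}$ at $h_0$. Almost surely, $M$ is analytic on $\R^2$ and $M(\lambda_0,0)>0$, so its Taylor series at the origin is not zero.

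Since $\beta/H$ is irrational, the exponents $k\beta+lH$, for integers $k,l\ge0$, are distinct. Therefore $T\mapsto M(T^\beta,T^H)$ is a nonzero analytic function on $(0,\infty)$, and its zeros are locally finite. Only countably many deterministic $T$ can be zeros with positive probability. Otherwise, infinitely many points of a compact interval would be zeros with probability at least some $c>0$, contradicting local finiteness by Fatou's lemma. For all other $T$, we have $\PP(\Omega_\cH)=1$.
\end{proof}

\begin{rem}
We do not know whether the exceptional set of times in case (b) can be nonempty. Nor do we claim that the density in Theorem \ref{analytic} is smooth outside the set $U$ of Theorem \ref{main}.
\end{rem}

The last example shows that irrationality is necessary in Theorem \ref{analytic}.

\begin{ex}\label{ex_rat}
Let $\beta=p/q$ be rational and let $\alpha>\frac12$ be arbitrary. We construct an equation satisfying Assumption \ref{A3}(a) for which the conclusion fails at every $T>0$. Put $Y_t=\int_0^tk_\alpha(t-s)\,\dd W_s$, with $r=1$. Convolution with $k_p$ is the $q$-th iterate of convolution with $k_\beta$. Hence $Y$, $t^p$ and any finite number of the processes $k_{pl}*(t^{pj}Y)$ are components of the solution of a system \eqref{sve} with constant $\sigma$ and strictly triangular polynomial drift. Such a system cannot explode.

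Let $\mathfrak A=\R[t^p,s^p,(t-s)^p]$, and let $\mathfrak B\supset\mathfrak A$ be the algebra generated by the monomials of degree $p$ in $(t,s)$. Then $\mathfrak B$ is a finitely generated $\mathfrak A$-module. The two algebras have the same field of fractions, because $z=s/t$ is the only common root, and a simple one, of the polynomials $w^p-z^p$ and $(1-w)^p-(1-z)^p$ in $w$. So there is a nonzero homogeneous polynomial $R$ with $R\,\mathfrak B\subset\mathfrak A$. Define
\[
F_t=\int_0^t(t-s)^{2p-1}R(t,s)^{p+1}Y_s\,\dd s,\qquad G_t=t^pF_t^2 .
\]
For $l\le p$, the kernel of $t^lF^{(l)}_t$ belongs to $(t-s)^{p-1}R\,\mathfrak B\subset(t-s)^{p-1}\mathfrak A$. Thus $t^lF^{(l)}$ is a linear combination of the components above, with coefficients polynomial in $t^p$. By Leibniz's rule, $G^{(p)}$ is a quadratic form in the $t^lF^{(l)}$. Since $G=k_p*G^{(p)}$, we can append $G$ to the system using $q$ further components.

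Now $(F_T,G_T)$ is a linear image of $X_T$. It lies on a parabola, and $F_T$ is a nondegenerate Gaussian variable. Hence the law of $X_T$ is not absolutely continuous on any affine subspace.
\end{ex}

\appendix
\section{Regularity of the solution after the noise is switched off}\label{app}
The following lemma was used to obtain \eqref{taylor}. We assume that the $V_i$ have linear growth, and that $b$ and all its derivatives are bounded on $[t_0,T]\times\R^d$.

\begin{lemma}\label{smooth}
Let $\ell=T-t_0\le T/2$ be small enough. Then $x=X^{[t_0]}$ is smooth on $[T-\ell/2,T]$, and
\[
\sup_{t\in[T-\ell/2,T]}|x^{(l)}(t)|=O(\ell^{-l}),\qquad l\ge1 .
\]
\end{lemma}
\begin{proof}
For $t>t_0$ we have $x(t)=\vartheta(t)+\int_{t_0}^tk_\beta(t-s)b(s,x(s))\,\dd s$, where
\[
\vartheta(t)=g(t)+\int_0^{t_0}k_\beta(t-s)b(s,X_s)\,\dd s+\sum_i\int_0^{t_0}k_\alpha(t-s)\sigma_i(s,X_s)\,\dd W^i_s .
\]
The curve $\vartheta$ is smooth on $(t_0,T]$. Differentiating the kernels and using the BDG inequality, we get $\vartheta^{(l)}(t)=O((t-t_0)^{\kappa-l})$ for $l\ge1$. Hence, for every $l\ge0$, the derivative of $(t-t_0)^l\vartheta^{(l)}(t)$ is $O((t-t_0)^{\kappa-1})$. This bound is integrable, so
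\begin{equation}\label{weighted}
\sup_{t_0<t\le T}(t-t_0)^l|\vartheta^{(l)}(t)|=O(1),\qquad l\ge0 .
\end{equation}
For $\theta\in[\frac12,1]$, the curve $x_\theta(t)=x(t_0+\theta\ell t)$, $t\in(0,1]$, solves
\[
x_\theta(t)=\vartheta(t_0+\theta\ell t)+(\theta\ell)^\beta\int_0^tk_\beta(t-s)\,b\big(t_0+\theta\ell s,x_\theta(s)\big)\,\dd s .
\]
For small $\ell$, the right-hand side is a contraction with constant $\frac12$ on the space of bounded continuous curves. By \eqref{weighted}, it depends smoothly on $\theta$. The implicit function theorem shows that $\theta\mapsto x_\theta$ is smooth. By induction, its derivatives are bounded by polynomials in the quantities \eqref{weighted}. Since $\partial_\theta^lx_\theta(1)=\ell^lx^{(l)}(t_0+\theta\ell)$, the lemma follows.
\end{proof}

\end{document}
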